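# The sharp isoperimetric inequality for minimal surfaces in Euclidean and hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact minimal surface of area $A$ and boundary length $L$ satisfies $L^2\ge 4\pi A$ in $\mathbb R^n$ and $L^2\ge 4\pi A+A^2$ in $\mathbb H^n$. There is no restriction on the codimension, the topology, or the number of boundary components. The same inequalities hold for all immersed surfaces when $L$ is replaced by $L+\int|H|$. Equality holds only for totally geodesic round discs.

## 1. Introduction

Let $M$ be $\mathbb R^n$ or $\mathbb H^n$, $n\ge3$, with curvature $-k$, where $k\in\{0,1\}$. Gimeno and Palmer [GP] derive Chern–Osserman inequalities in both spaces from an isoperimetric inequality for the *extrinsic balls* of a minimal surface [P]. The basic isoperimetric question, which goes back to Carleman, concerns *all* domains: does every compact minimal surface in $M$ satisfy the inequality

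$$L^2\ge 4\pi A+kA^2 \tag{1}$$

of a totally geodesic plane?

**Previous results in $\mathbb R^n$.** Inequality (1) was proved:

- for discs by Carleman [Ca], and for connected boundary by Reid [Rei] and Hsiung [Hs];
- for annuli by Osserman–Schiffer [OS] and Feinberg [F];
- under weaker connectedness assumptions on the boundary by Li–Schoen–Yau [LSY] and Choe [Ch], which cover two boundary components;
- for area minimizers by Almgren [A].

For general minimal surfaces, Simon proved $L^2\ge2\pi A$ and Stone [S] proved $L^2\ge2\sqrt2\,\pi A$. Brendle [B] proved the sharp inequality for minimal submanifolds of any dimension and codimension at most two. Han and Xu [HX] recently reached codimension four; see also [T]. In arbitrary codimension, sharp $L^p$ Sobolev inequalities are now known for $p\ge2$ [CM, XZ], but these do not include the isoperimetric case $p=1$.

**Previous results in $\mathbb H^n$.** Choe and Gulliver [CG] proved (1) when the boundary is radially connected, and in particular when it has at most two components.

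To my knowledge, (1) was therefore open in $\mathbb R^n$ for $n\ge7$ and in $\mathbb H^n$ for every $n\ge3$. We prove it in all cases.

**Theorem.** *Let $\Sigma$ be a nonempty compact surface, with smooth and possibly empty boundary, smoothly immersed in $M$. It need not be connected or orientable. Let $H$ be the trace of its second fundamental form. Then*

$$\Big(|\partial\Sigma|+\int_\Sigma|H|\Big)^2\ \ge\ 4\pi|\Sigma|+k|\Sigma|^2 .$$

*Equality holds if and only if $\Sigma$ is a round disc in a totally geodesic plane.*

This gives the sharp Michael–Simon inequality for surfaces in every codimension, in both geometries.

**Corollary.** *For every smooth $f\ge0$ on $\Sigma$,*

$$\Big(\int_\Sigma\big(|\nabla f|+f|H|\big)+\int_{\partial\Sigma}f\Big)^2\ \ge\ 4\pi\int_\Sigma f^2+k\Big(\int_\Sigma f\Big)^2 .$$

**Method.** We intersect $\Sigma$ with a random totally geodesic subspace of codimension two and bound the second moment of the number of intersection points. This number is even unless the subspace links a boundary component. It follows that a counterexample must have large boundary components. We deduce that one component carries most of $|\partial\Sigma|+\int|H|$. A separate argument, based on a Bonnesen inequality for cones, shows that the remainder cannot be both small and nonzero. The method is two-dimensional, and we make no claim about higher-dimensional submanifolds.

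Several ingredients have precedents. Integrating the monotonicity formula over its centre is the idea behind the estimates of Simon and Stone. Second moments of linking numbers were used by Banchoff and Pohl [BP]. The vector field in Lemma 3 modifies Hélein's calibration [He]. Comparison with cones is the method of [Ch, CG].

## 2. Notation

Put $(\operatorname{sn}r,\operatorname{cs}r)=(r,1)$ if $k=0$ and $(\sinh r,\cosh r)$ if $k=1$. Set

$$\operatorname{tn}=\frac{\operatorname{sn}}{\operatorname{cs}},\qquad T=\frac{\operatorname{sn}}{1+\operatorname{cs}} .$$

Thus $T(r)$ is $r/2$ or $\tanh(r/2)$. Let $a(L)\ge0$ solve $L^2=4\pi a+ka^2$. The function $a$ is increasing and strictly convex, and

$$a(2\pi\operatorname{sn}R)=2\pi\operatorname{sn}R\;T(R),\qquad a'(2\pi\operatorname{sn}R)=\operatorname{tn}R .$$

Its tangent line at $2\pi\operatorname{sn}R$ is

$$a_R(L)=L\operatorname{tn}R-2\pi\operatorname{sn}R\,\big(\operatorname{tn}R-T(R)\big)\ \le\ a(L).$$

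Let $\sigma$ be the sum of arclength on $\partial\Sigma$ and $|H|\,dA$. Let $\nu$ be the outward conormal on $\partial\Sigma$, and $-H/|H|$ at interior points where $H\neq0$. For ambient vector fields $Y$,

$$\int_\Sigma\operatorname{div}_\Sigma Y\,dA=\int\langle Y,\nu\rangle\,d\sigma. \tag{2}$$

Write $A=|\Sigma|$ and $\Lambda=\sigma(\Sigma)$. The inequality to be proved is $A\le a(\Lambda)$. The boundary components are $\Gamma_1,\Gamma_2,\dots$, with lengths $L_1\ge L_2\ge\cdots$. An inequality between $A$ and $\Lambda$ extends to surfaces with corners by rounding the corners.

Let $r$ be the ambient distance from a point. Let $v$ and $w$ be the lengths of the components of $\nabla r$ tangent and normal to $\Sigma$, so that $v^2+w^2=1$. Then

$$\operatorname{div}_\Sigma\big(\varphi(r)\nabla r\big)=\varphi'\,(1-w^2)+\varphi\,\frac{\operatorname{cs}r}{\operatorname{sn}r}\,(1+w^2). \tag{3}$$

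In particular,

$$\operatorname{div}_\Sigma(T\nabla r)\ge1,\qquad \operatorname{div}_\Sigma\nabla r\ge k,\qquad \operatorname{div}_\Sigma\frac{\nabla r}{\operatorname{sn}r}=\frac{2w^2\operatorname{cs}r}{\operatorname{sn}^2r}. \tag{4}$$

## 3. Cones

Let $\Gamma$ be a smooth closed curve of length $L$, parametrized by arclength, and let $r$ be the distance from a point $o$. The geodesic cone over $\Gamma$ with vertex $o$ has area

$$\mathcal C_o(\Gamma)=\int_\Gamma T(r)\sqrt{1-\dot r^2}\,ds .$$

The angle that $\Gamma$ sweeps at $o$ has differential $\sqrt{1-\dot r^2}\,ds/\operatorname{sn}r$. If $\Gamma$ is a component of $\partial\Sigma$, then $\nu\perp\Gamma$, so

$$\int_\Gamma\langle T\nabla r,\nu\rangle\,ds\le\mathcal C_o(\Gamma). \tag{5}$$

We use the classical fact that a closed curve of length less than $2\pi$ on a unit sphere lies in an open hemisphere.

**Lemma 1.**

*(a) If $\overline B_R(o)$ is the smallest ball containing $\Gamma$, then $\mathcal C_o(\Gamma)\le a_R(L)$.*

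*(b) If $o$ is any point of the convex hull of $\Gamma$, then $\mathcal C_o(\Gamma)\le a(L)$.*

*Proof.* (a) For a subarc $\Gamma'$ put

$$I(\Gamma')=\int_{\Gamma'}\big(\operatorname{tn}R-T(r)\sqrt{1-\dot r^2}\big)\,ds .$$

The integrand is nonnegative. Put $\lambda=\operatorname{sn}R\,(\operatorname{tn}R-T(R))$. We must show that $I(\Gamma)\ge2\pi\lambda$.

*Claim.* Let $0\le\psi\le\pi/2$. Suppose $\Gamma'$ starts on $\partial B_R(o)$ and stops when it has first swept the angle $\psi$ or first reached $o$, whichever happens earlier. Then $I(\Gamma')\ge\lambda\psi$.

To prove this, use Fermi coordinates $(x,z)$ on the plane of curvature $-k$, with metric $dx^2+\operatorname{cs}^2x\,dz^2$. Let $(r,\vartheta)$ be polar coordinates, with the positive $z$-axis at $\vartheta=\pi/2$. Develop $\Gamma'$ into this plane by keeping $r(s)$ and letting $\vartheta$ increase from $\pi/2-\psi$ by the swept angle. The developed arc has unit speed and ends on the $z$-axis. On the strip $|x|\le R$ consider

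$$\omega=\operatorname{sn}x\,dz-\sqrt{\operatorname{tn}^2R-\operatorname{tn}^2x}\;dx,\qquad \omega_0=\operatorname{sn}r\;T(r)\,d\vartheta .$$

Both are primitives of the area form, so $\omega-\omega_0$ is exact. Both vanish on vectors tangent to the $z$-axis.

We have $|\omega|=\operatorname{tn}R$, so $I(\Gamma')\ge\int(\omega-\omega_0)$ along the developed arc. This integral may be computed instead along the circle $r=R$, from $\vartheta=\pi/2-\psi$ to $\pi/2$. There $\partial_xr=\operatorname{tn}x/\operatorname{tn}R$, so $\omega$ takes the value $\operatorname{tn}R$ on the unit tangent. The integral is therefore $\lambda\psi$, which proves the claim.

Since the ball is smallest, there are finitely many points of $\Gamma\cap\partial B_R(o)$ whose unit directions from $o$ have $0$ in their convex hull. Order them along $\Gamma$, and let $\phi_j\in[0,\pi]$ be the angles between consecutive directions. The resulting spherical polygon lies in no open hemisphere, so $\sum\phi_j\ge2\pi$.

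The $j$-th arc of $\Gamma$ either passes through $o$ or sweeps an angle at least $\phi_j$. Apply the claim from both of its ends with $\psi=\phi_j/2$. The two subarcs have disjoint interiors. Hence $I(\Gamma)\ge\lambda\sum\phi_j\ge2\pi\lambda$.

(b) This is essentially the cone inequality of [Ch, CG]. By continuity in $o$ we may assume $o\notin\Gamma$. The directions from $o$ to $\Gamma$ lie in no open hemisphere, so the total swept angle $\Phi$ is at least $2\pi$.

Develop $\Gamma$ into the two-dimensional cone of curvature $-k$ and vertex angle $\Phi$, which is a CAT$(-k)$ space. The developed curve has length $L$ and winds once around a region of area $\mathcal C_o(\Gamma)$. By Reshetnyak's majorization theorem [Res], there is a $1$-Lipschitz map from a convex domain of perimeter $L$ in the model plane that takes the boundary to this curve, preserving arclength. Its image covers the region. Hence $\mathcal C_o(\Gamma)\le a(L)$. ∎

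## 4. A second moment estimate

Let $G_0:M\to\mathbb R^2$ consist of the first two coordinates of $\mathbb R^n$, or the first two spacelike coordinates of the hyperboloid model. Let

$$\mathcal G=\{G_0\circ g: g\in\operatorname{Isom}M\}.$$

This is a quotient of unimodular groups, so it has an invariant measure $dG$. Let $N(G)$ be the number of points of $\Sigma$ at which $G$ vanishes. Let $\theta(x)$ be the number of points of $\Sigma$ with the same image as $x$. For $x,y\in\Sigma$ with distinct images, let $r$ be their ambient distance, and let $w_x(y)$ be the value at $x$ of the quantity $w$ for the distance from $y$.

**Lemma 2.** *The measure $dG$ can be normalized so that $\int N\,dG=2\pi A$, and likewise for every smooth map of a surface into $M$. With this normalization,*

$$\int N^2\,dG\le2\pi\int_\Sigma\theta\,dA+\iint_{r>0}\frac{2w_x(y)^2}{\operatorname{sn}^2r}\,dA(x)\,dA(y).$$

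*Proof.* The maps $G$ that vanish at $x$ correspond, through their gradients, to orthonormal $2$-frames in $T_xM$. By invariance, the measure $\delta(G(x))\,dG$ is a constant multiple of the uniform probability measure on these frames. Choose the constant to be $2\pi(n-1)$.

For a fixed $2$-plane $P\subset T_xM$, the mean of $|\det dG_x|_P|$ over frames is $1/(n-1)$. Indeed, the parallelogram spanned by two independent standard Gaussian vectors has mean area $n-1$ in $\mathbb R^n$, and its projection to $P$ has mean area $1$. The coarea formula now gives Crofton's formula

$$\int\sum_{G(x)=0}f(x)\,dG=2\pi\int_\Sigma f\,dA .$$

Taking $f=1$ gives the first assertion. Taking $f=\theta$ counts the ordered pairs of zeros with the same image.

Again by the coarea formula, the pairs of zeros with distinct images have density

$$\int|\det dG_x|_{T_x\Sigma}|\;|\det dG_y|_{T_y\Sigma}|\;\delta(G(x))\,\delta(G(y))\,dG \tag{6}$$

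on $\Sigma\times\Sigma$. Let $u$ be the unit direction from $x$ to $y$. If $G(x)=0$, then $G(y)=\operatorname{sn}r\;dG_x(u)$. The vector $dG_x(u)$ is distributed as two coordinates of a uniform point of $S^{n-1}$, so its density at $0$ is $(n-2)/2\pi$. Thus $\delta(G(x))\delta(G(y))\,dG$ has total mass $(n-1)(n-2)/\operatorname{sn}^2r$.

Under this measure, the frame at $x$ is uniformly distributed in $u^\perp$. The unit $2$-vector of $T_x\Sigma$ projects to an element of $\bigwedge^2u^\perp$ of length $w_x(y)$. The mean square of the first determinant in (6) is therefore $w_x(y)^2/\binom{n-1}2$. The same holds at $y$. By Cauchy–Schwarz, (6) is at most

$$\frac{2w_x(y)w_y(x)}{\operatorname{sn}^2r}\le\frac{w_x(y)^2+w_y(x)^2}{\operatorname{sn}^2r}.$$

Integrating over $\Sigma\times\Sigma$ proves the lemma. ∎

Fix the constants

$$\mu=\frac1{\sqrt3},\qquad\gamma=1-\mu,\qquad\alpha=2-\sqrt3,\qquad\beta=\mu-\alpha .$$

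They satisfy $\alpha+\beta+\gamma=1$, $\mu\beta=\gamma^2$, $(\beta+\gamma)^2=2\alpha$ and $0<\beta<\gamma$. Put

$$\varphi(r)=\frac{\mu\operatorname{cs}r+\gamma}{\operatorname{sn}r}.$$

**Lemma 3.** *Fix $y\in M$ and a unit vector $\xi\in T_yM$. Let $r$ be the distance from $y$, and let $c(x)$ be the cosine of the angle at $y$ between $\xi$ and the geodesic to $x$. The field*

$$Y=(\alpha+\beta c)\nabla r-\gamma\operatorname{sn}r\,\nabla c$$

*on $M\setminus\{y\}$ satisfies $|Y|\le\mu$, and $\operatorname{div}_PY\ge c\,\varphi(r)$ for every tangent $2$-plane $P$.*

*Proof.* Put $e=\operatorname{sn}r\,\nabla c$. Then $e\perp\nabla r$ and $|e|^2=1-c^2$. Using $\mu\beta=\gamma^2$, we get

$$|Y|^2=\mu^2-(\gamma^2-\beta^2)(1-c)^2\le\mu^2 .$$

Write $C=\operatorname{cs}r\ge1$ and $j=\langle e,(\nabla r)^P\rangle$, where the superscript denotes projection onto $P$. The component of $(\nabla r)^P$ orthogonal to $\nabla r$ has length $vw$, so $|j|\le|e|vw$.

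The function $\zeta=c\operatorname{sn}r$ is a linear coordinate, so $\nabla^2\zeta=k\zeta g$. Since $e=\nabla\zeta-cC\nabla r$, formula (3) gives

$$\operatorname{sn}r\,\operatorname{div}_Pe=-c(1+w^2)-Cj .$$

Consequently

$$\operatorname{sn}r\,\operatorname{div}_PY=(1+w^2)\big[(\alpha+\beta c)C+\gamma c\big]+(\beta+\gamma C)j .$$

Subtracting $c(\mu C+\gamma)$, we obtain

$$\operatorname{sn}r\,(\operatorname{div}_PY-c\varphi)\ge Q(\beta+\gamma,\beta+\gamma)+(C-1)\,Q(\beta,\gamma),$$

where

$$Q(p,q)=\alpha(1-c)v^2+\big(2\alpha+(p-\alpha)c\big)w^2-q\sqrt{1-c^2}\,vw .$$

This quadratic form in $(v,w)$ is nonnegative provided that

$$4\alpha\big(2\alpha+(p-\alpha)c\big)\ge q^2(1+c).$$

The condition is affine in $c$, so it suffices to check $c=\pm1$. At $c=-1$ it reads $p\le3\alpha$, which holds because $\beta+\gamma=\sqrt3-1<3\alpha$. At $c=1$ it reads $2\alpha(\alpha+p)\ge q^2$. For the first pair $(p,q)$ this is an equality. For the second it reduces to $2\alpha\ge\beta$, which is true. ∎

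Set

$$\kappa=2-2\mu=0.84529\ldots$$

**Proposition 4.** *Every $\Sigma$ satisfies*

$$\Lambda^2\ge2\sqrt3\,\pi A+kA^2. \tag{7}$$

*If $A\ge a(\Lambda)$, then $\partial\Sigma\neq\emptyset$ and*

$$\sum_ia(L_i)\ge\kappa\,a(\Lambda). \tag{8}$$

*Proof.* By (3),

$$\operatorname{div}_\Sigma(\varphi\nabla r)=\mu k+w^2\,\frac{\mu\operatorname{cs}^2r+2\gamma\operatorname{cs}r+\mu}{\operatorname{sn}^2r}\ge\mu k+\frac{2w^2}{\operatorname{sn}^2r}.$$

For almost every $q\in\Sigma$, the image of $q$ is not in the image of $\partial\Sigma$. For such $q$, let $r_q$ be the distance from $q$. Apply (2) outside a small ball about $q$, and let the radius tend to zero. Since $r\varphi(r)\to1$,

$$2\pi\theta(q)+\mu kA+\int_\Sigma\frac{2w_x(q)^2}{\operatorname{sn}^2r_q}\,dA(x)\le\int\varphi(r_q)\langle\nabla r_q,\nu\rangle(y)\,d\sigma(y).$$

Integrate over $q$. Fubini's theorem applies because $\int_\Sigma r^{-1}dA$ is bounded uniformly in the centre.

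For fixed $y$, we have $\langle\nabla r_q,\nu\rangle(y)=c(q)$, where $c$ is the function of Lemma 3 for $\xi=-\nu(y)$. The field $Y$ of that lemma is bounded, so its singularity contributes nothing to (2). Hence

$$\int_\Sigma c\,\varphi\,dA\le\int\langle Y,\nu\rangle\,d\sigma\le\mu\Lambda .$$

Together with Lemma 2, this gives

$$\int N^2\,dG\le\mu(\Lambda^2-kA^2). \tag{9}$$

Since $N^2\ge N$, inequality (7) follows. In particular $\Lambda>0$.

Now cap each $\Gamma_i$ with the cone of Lemma 1(a), whose area is at most $a(L_i)$. This produces a map of a closed surface into $M$. A map from a closed surface to $\mathbb R^2$ has degree zero mod $2$. Thus, for almost every $G$ with $N(G)$ odd, $G$ has a zero on one of the cones. By Crofton's formula, the set of such $G$ has measure at most $2\pi\sum a(L_i)$.

Every integer $N\geq 0$ satisfies $2N\le N^2+\mathbf 1_{\{N\text{ odd}\}}$. Integrating and using (9),

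$$4\pi A\le\mu(\Lambda^2-kA^2)+2\pi\sum_ia(L_i).$$

If $A\ge a(\Lambda)$, then $\Lambda^2-kA^2\le4\pi A$. Hence $\sum a(L_i)\ge\kappa A\ge\kappa a(\Lambda)>0$. ∎

## 5. One boundary component dominates

In $\mathbb R^n$, inequality (8) already forces $L_1$ to be close to $\Lambda$. In $\mathbb H^n$ the function $a$ is asymptotically linear, so large surfaces need a further estimate. For $k=1$ put $D(L)=L-a(L)$.

**Lemma 5.** *If $k=1$ and $\Sigma$ has at least two boundary components, then*

$$\Lambda-A\ge D(L_1)+\varepsilon D(L_2),\qquad\varepsilon=\tfrac2{19}.$$

*Proof.* Call a smooth function $U$ on $\mathbb H^n$ *admissible* if $|\nabla U|\le1$ and the trace of $\nabla^2U$ on every $2$-plane is at least $1$. For such $U$, formula (2) gives

$$\Lambda-A\ge\int\big(1-\langle\nabla U,\nu\rangle\big)\,d\sigma, \tag{10}$$

and the integrand is nonnegative. The functions $U_y=\log(1+\cosh r_y)$ are admissible, because $\nabla U_y=T\nabla r_y$. So are Busemann functions, and convex combinations of admissible functions.

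Let $K_i$ be the convex hull of $\Gamma_i$. Choose $y_i\in K_i$ realizing $d=\operatorname{dist}(K_1,K_2)$, and write $U_i=U_{y_i}$. By (5) and Lemma 1(b),

$$\int_{\Gamma_i}\big(1-\langle\nabla U_i,\nu\rangle\big)\,ds\ge D(L_i),\qquad i=1,2. \tag{11}$$

Put $z_0=\log9$.

*Case $d\le z_0$.* Fix $x\in\Gamma_2$. The vector $p=\nabla U_y(x)$ is, up to sign, the coordinate of $y$ in the Poincaré ball centred at $x$. As a function of $y$, the quantity $\log(1-\langle p,\nu\rangle)$ therefore has gradient of length

$$\frac{1-|p|^2}{2(1-\langle p,\nu\rangle)}\le1 .$$

Hence $1-\langle\nabla U_1,\nu\rangle\ge e^{-d}(1-\langle\nabla U_2,\nu\rangle)$ on $\Gamma_2$. Since $e^{-d}\ge1/9>\varepsilon$, the lemma follows from (10) with $U=U_1$.

*Case $d>z_0$.* Let $\varrho$ be the distance from the geodesic through $y_1$ and $y_2$. Let $z$ be the arclength coordinate of the nearest point on this geodesic, with $z(y_1)=0$ and $z(y_2)=d$. Then $K_1\subset\{z\le0\}$ and $K_2\subset\{z\ge d\}$.

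The function $z+\log\cosh\varrho$ is a Busemann function, so

$$W=\varepsilon U_2+(1-\varepsilon)(z+\log\cosh\varrho)$$

is admissible. With $h=1/\cosh\varrho\in(0,1]$, the hyperbolic Pythagorean theorem gives

$$W-U_1=\varepsilon\log\big(h+\cosh(d-z)\big)+(1-\varepsilon)z-\log(h+\cosh z).$$

On $\{z=0\}$ this is at most $\varepsilon\log\cosh d$. On $\{z=z_0\}$, since $\cosh(d-z_0)\ge e^{-z_0}\cosh d$, it is at least

$$\varepsilon\log\cosh d+\tfrac{15}{19}\log9-\log\tfrac{50}9\ >\ \varepsilon\log\cosh d+0.01 .$$

After subtracting a constant from $W$, we therefore have $W-U_1<-\eta$ on $\{z=0\}$ and $W-U_1>\eta$ on $\{z=z_0\}$, for some $\eta>0$.

Choose a smooth convex function $\chi$ with $\chi(t)=0$ for $t\le-\eta$ and $\chi(t)=t$ for $t\ge\eta$. Define

$$U=\begin{cases}U_1,&z\le0,\\ U_1+\chi(W-U_1),&0\le z\le z_0,\\ W,&z\ge z_0.\end{cases}$$

This function is smooth. It is admissible because $0\le\chi'\le1$ and $\chi''\ge0$. On $\Gamma_1$ we have $\nabla U=\nabla U_1$. On $\Gamma_2$ we have $1-\langle\nabla U,\nu\rangle\ge\varepsilon(1-\langle\nabla U_2,\nu\rangle)$. Now apply (10) and (11). ∎

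For $E\ge1$ define the increasing function

$$X(E)=\frac8{15}\cdot\frac{E}{E+1}\cdot\frac{4E-1}{5E+3}.$$

We will use the values $X(1)=\frac1{10}$, $X(\frac32)=\frac{16}{105}>\frac3{20}$ and $X(\frac{10}3)=\frac{592}{2301}>\frac14$. When $\partial\Sigma\ne\emptyset$, write

$$L_1=2\pi\operatorname{sn}\rho,\qquad b=\Lambda-L_1 .$$

**Proposition 6.** *If $A\ge a(\Lambda)$, then $b<X(e^{k\rho})\,L_1$.*

*Proof.* Put $S=k\Lambda/2\pi$. Suppose that $b\ge xL_1$ for some $0<x\le1$. Then every $L_i\le\Lambda/(1+x)$, and $\sum L_i\le\Lambda$. By (8) and the convexity of $a$,

$$\kappa\le g(S,x):=\frac{a\big(\frac{\Lambda}{1+x}\big)+a\big(\frac{x\Lambda}{1+x}\big)}{a(\Lambda)}=\frac{\sqrt{1+\big(\frac S{1+x}\big)^2}+\sqrt{1+\big(\frac{xS}{1+x}\big)^2}-2}{\sqrt{1+S^2}-1}.$$

For $k=0$ the last expression means its limit as $S\to0$.

The function $g$ is increasing in $S$, because for $k=1$ the quantity $La'(L)/a(L)=1+(1+L^2/4\pi^2)^{-1/2}$ is decreasing. Direct evaluation gives

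$$g(\tfrac12,\tfrac1{10})<0.8430,\qquad g(2,\tfrac3{20})<0.8411,\qquad g(\tfrac{24}7,\tfrac14)<0.8292 .$$

All three numbers are less than $\kappa$. This settles three ranges of $S$.

- If $S\le\frac12$, which includes the whole Euclidean case, then $b<L_1/10$.
- If $\frac12<S\le2$, then $b<3L_1/20$. Hence $\sinh\rho>10/23$, and $e^\rho>3/2$.
- If $2<S\le\frac{24}7$, then $b<L_1/4$. Hence $\sinh\rho>8/5$, and $e^\rho>10/3$.

Now let $S>24/7$. As in the third range, it suffices to show that $b<L_1/4$. Put $t=a(\Lambda)/\Lambda>3/4$ and $t_i=a(L_i)/L_i$, with $t_2=0$ if the boundary is connected. Then $t_2\le t_1\le t$, and (8) gives

$$\kappa t\Lambda\le t_1L_1+t_2b. \tag{12}$$

In particular $t_1\ge\kappa t$.

We have $D(\Lambda)=4\pi t/(1+t)$, and similarly for $L_i$. Since $\Lambda-A\le D(\Lambda)$, Lemma 5 yields

$$t_2\le\frac{19}2\cdot\frac{(t-t_1)(1+t_2)}{(1+t)(1+t_1)}\le\frac{38}7(t-t_1).$$

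If $b\ge L_1/4$, then (12) gives

$$\kappa t\le\frac{4t_1+t_2}5\le\frac{38t-10t_1}{35}\le\frac{38-10\kappa}{35}\,t .$$

Thus $\kappa\le38/45=0.8444\ldots$, which is false. ∎

## 6. The remainder cannot be small

**Proposition 7.** *Suppose that $\Gamma_1\subset\overline B_R(o)$, that $b>0$, and that*

$$A\ge\mathcal C_o(\Gamma_1)+b\operatorname{tn}R. \tag{13}$$

*Then $b>X(e^{kR})\cdot2\pi\operatorname{sn}R$.*

*Proof.* We show that a large part of $\Sigma$ lies outside a slightly larger ball and can be cut off along a short curve. We then apply (7) to that part.

Let $r$ be the distance from $o$. Let $\sigma'$ be $\sigma$ with the arclength on $\Gamma_1$ removed. It has mass $b$ and agrees with $\sigma$ on $\{r>R\}$. Almost every $t>R$ is a regular value of $r$ on both $\Sigma$ and $\partial\Sigma$. For such $t$ put

$$B(t)=|\Sigma\cap\{r>t\}|,\qquad b_t=\sigma(\{r>t\}),$$

$$\ell(t)=|\Sigma\cap\{r=t\}|,\qquad F(t)=\int_{\Sigma\cap\{r=t\}}v\,ds .$$

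Also define

$$f(t)=b\,\frac{1-k\operatorname{tn}R}{1-kT(t)},$$

and define $R'$ by $\operatorname{sn}R'=\frac65\operatorname{sn}R$.

*Step 1: the exterior area is large.* Apply (2) and (4) to $\nabla r$ on $\{r\ge t\}$. This gives $kB+F\le b_t$. Apply them to $T\nabla r$ on $\{r\le t\}$, and use (5):

$$A-B\le\mathcal C_o(\Gamma_1)+T(t)(b-b_t+F)\le\mathcal C_o(\Gamma_1)+T(t)(b-kB).$$

By (13),

$$B(t)\ge b\,\frac{\operatorname{tn}R-T(t)}{1-kT(t)}. \tag{14}$$

The right side is decreasing in $t$.

*Step 2: some slice is short.* Applying (2) to $T\nabla r$ on all of $\Sigma$ and using (13), we get $\int T\,d\sigma'\ge b\operatorname{tn}R$. Hence

$$\int(1-kT)\,d\sigma'\le b(1-k\operatorname{tn}R).$$

The function $\operatorname{sn}r\,(1-kT(r))$ equals $r$ or $1-e^{-r}$, so it is increasing. Therefore

$$\int_{\{r>R\}}\frac{d\sigma}{\operatorname{sn}r}\le\frac{f(R)}{\operatorname{sn}R}.$$

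Consider the nondecreasing function

$$m(t)=\frac{f(R)}{\operatorname{sn}R}-\int_{\Sigma\cap\{r>t\}}\frac{2w^2\operatorname{cs}r}{\operatorname{sn}^2r}\,dA .$$

Applying (2) to $\nabla r/\operatorname{sn}r$ on $\{r\ge t\}$ gives $0\le F(t)\le m(t)\operatorname{sn}t$. By the coarea formula,

$$m'(t)=\frac{2\operatorname{cs}t}{\operatorname{sn}^2t}\int_{\{r=t\}}\frac{w^2}v\,ds .$$

Since $1/v=v+w^2/v$, Cauchy–Schwarz gives

$$\ell^2\le F\Big(F+\int_{\{r=t\}}\frac{w^2}v\,ds\Big)\le m^2\operatorname{sn}^2t+\frac{mm'\operatorname{sn}^3t}{2\operatorname{cs}t}.$$

Equivalently, $4\operatorname{sn}t\operatorname{cs}t\;\ell^2\le(m^2\operatorname{sn}^4t)'$. The function $m^2\operatorname{sn}^4t$ is nonnegative and nondecreasing for $t>R$, and $m\le f(R)/\operatorname{sn}R$. Thus

$$\int_R^{R'}4\operatorname{sn}t\operatorname{cs}t\;\ell(t)^2\,dt\le\big(\tfrac65\big)^4f(R)^2\operatorname{sn}^2R .$$

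The weight $4\operatorname{sn}t\operatorname{cs}t$ has integral $\frac{22}{25}\operatorname{sn}^2R$ over $[R,R']$, and $(\frac65)^4\cdot\frac{25}{22}<1.54^2$. So there is a regular value $t\in(R,R')$ with

$$\ell(t)\le1.54\,f(R)\le1.54\,f(R'). \tag{15}$$

*Step 3: an elementary bound.* Put

$$q=\frac{\operatorname{tn}R-T(R')}{1-k\operatorname{tn}R}.$$

We claim that

$$\tfrac{8}{15}\pi q\ge X(e^{kR})\cdot2\pi\operatorname{sn}R. \tag{16}$$

For $k=0$ this holds because $q=2R/5>3R/8$.

For $k=1$, let $E=e^R$ and $E_*=(5E-1)/4$. Then

$$\frac{\sinh\log E_*}{\sinh R}=\frac{5E(5E+3)}{4(5E-1)(E+1)}\ge\frac65,$$

because $5E^2-21E+24>0$. Hence $e^{R'}\le E_*$, and

$$q=\frac{1+E^2}{1+e^{R'}}-1\ge\frac{(4E-1)(E-1)}{5E+3}.$$

Since $2\sinh R=(E-1)(E+1)/E$, this is (16). In particular $q>0$.

*Step 4: conclusion.* Write $f_1=f(R')$. Then $b=(1+kq)f_1\ge f_1$. For the value $t$ found in Step 2, inequality (14) gives $B(t)\ge qf_1$.

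Apply (7) to $\Sigma\cap\{r\ge t\}$. By (15), its value of $\Lambda$ is $b_t+\ell(t)\le b+1.54f_1$. Since $kqf_1=b-f_1$, we obtain

$$2\sqrt3\,\pi qf_1\le(b+1.54f_1)^2-(b-f_1)^2=2.54f_1(2b+0.54f_1)\le2.54^2f_1b .$$

As $2\sqrt3/2.54^2=0.5369\ldots>8/15$, it follows that $b>\frac8{15}\pi q$. Now use (16). ∎

## 7. Proofs of the main results

*Proof of the Theorem.* Suppose that $A\ge a(\Lambda)$. We show that $A=a(\Lambda)$ and that $\Sigma$ is a round disc.

By Proposition 4, the boundary is nonempty. Let $\overline B_{R_0}(o)$ be the smallest ball containing $\Gamma_1$, and put $R=\max(R_0,\rho)$. Then

$$\mathcal C_o(\Gamma_1)\le a_R(L_1).$$

If $R=R_0$, this is Lemma 1(a). If $R=\rho$, it follows from the same lemma because $a_{R_0}(L_1)\le a(L_1)=a_\rho(L_1)$. Therefore

$$A\ge a(\Lambda)\ge a_R(\Lambda)=a_R(L_1)+b\operatorname{tn}R\ge\mathcal C_o(\Gamma_1)+b\operatorname{tn}R .$$

If $b>0$, Proposition 7 gives

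$$b>X(e^{kR})\cdot2\pi\operatorname{sn}R\ge X(e^{k\rho})L_1,$$

which contradicts Proposition 6.

Hence $b=0$, so $\Sigma$ is minimal and $\partial\Sigma=\Gamma_1$. By (2), (4), (5) and Lemma 1(a),

$$A\le\mathcal C_o(\Gamma_1)\le a_{R_0}(L_1)\le a(L_1)=a(\Lambda)\le A .$$

Thus $A=a(\Lambda)$, and the inequality of the Theorem is proved.

It remains to identify $\Sigma$. Strict convexity of $a$ gives $R_0=\rho$. The equality $\mathcal C_o(\Gamma_1)=T(\rho)L_1$ then forces $r\equiv\rho$ on $\Gamma_1$. So the radial projection of $\Gamma_1$ is a smooth regular spherical curve of length $2\pi$.

The proof of Lemma 1(a) inscribes in this curve a geodesic polygon of length at least $2\pi$. The curve is therefore piecewise geodesic. Being smooth, it is a great circle traversed once. Thus $\Gamma_1$ is a round circle bounding a totally geodesic disc $\Omega$ of area $A$.

By (2) and (4), the minimal surface $\Sigma$ has no closed components. Any linear coordinate $\zeta$ that vanishes on the plane of $\Omega$ satisfies $\Delta_\Sigma\zeta=2k\zeta$ and vanishes on $\partial\Sigma$. By the maximum principle, $\Sigma$ lies in that plane. It covers $\Omega$, by degree mod $2$, and has the same area. Hence the immersion is a diffeomorphism onto $\Omega$. Conversely, round discs give equality. ∎

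*Proof of the Corollary.* Let $A(t)$ and $\Lambda(t)$ be the quantities associated with the surface $\{f\ge t\}$, for almost every $t>0$. By the coarea formula, the Theorem, and the triangle inequality in $\mathbb R^2$,

$$\int_\Sigma\big(|\nabla f|+f|H|\big)+\int_{\partial\Sigma}f=\int_0^\infty\Lambda(t)\,dt\ge\Big[4\pi\Big(\int_0^\infty\!\sqrt{A(t)}\,dt\Big)^2+k\Big(\int_0^\infty\! A(t)\,dt\Big)^2\Big]^{1/2}.$$

Finally, $\int_0^\infty A(t)\,dt=\int_\Sigma f$, and $\int_0^\infty\sqrt{A(t)}\,dt\ge\|f\|_{L^2}$ by Minkowski's inequality. ∎
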